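\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Zhu}{Zhu}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\vac}{|0\rangle}
\allowdisplaybreaks

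\begin{document}
\title{Associated Varieties and Rationality of Simple $W$-algebras of Type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the associated variety of the simple $W$-algebra of $\fsl(N)$ for every nilpotent element and every non-critical level. For the zero nilpotent element, this proves the conjecture of Shan, Yan and Zhao in type $A$. We deduce that a simple $W$-algebra of type $A$ is rational if and only if it is lisse, if and only if it is exceptional in the sense of Kac and Wakimoto.
\end{abstract}

\section{Introduction}

The quantum Drinfeld--Sokolov reduction $H_f$ turns the affine vertex algebra $V^k=V^k(\fsl(N))$ into the $W$-algebra $\W^k(\fsl(N),f)$ of a nilpotent element $f$ (\cite{KRW}, \cite{KW04}). These algebras are closely tied to affine Yangians. Ueda \cite{U1} computed the OPEs for $f$ of type $(2^n,1^{m-n})$ and obtained a homomorphism from Guay's affine Yangian with $-\varepsilon/\hbar=k+N$. He treated a general $f$ in \cite{U2}. Such constructions are uniform in the parameter $\kappa=k+N$. When $\kappa$ is a positive rational number, the $W$-algebra usually has proper ideals, and one wants to know its simple quotient $\W_k(\fsl(N),f)$. The basic invariant of this quotient is its associated variety, a closed subset of the Slodowy slice $\mathcal S_f\subset\fsl(N)$. The quotient is called lisse if this variety is a point, and quasi-lisse if it has finitely many symplectic leaves. Kac and Wakimoto \cite{KW08} posed the problem of finding all rational simple $W$-algebras.

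Arakawa found the variety of the simple affine vertex algebra $L_k$ at admissible levels \cite{A15a}, and that of the $W$-algebras at the critical level \cite{A12}. The exceptional $W$-algebras of type $A$ are lisse \cite{A15a} and rational (\cite{A15b}, \cite{AvE}). At non-admissible levels, the variety of $L_k(\fsl(N))$ was computed for special families, such as $k=-1$, $k=-N/2$ with $N$ even \cite{AM}, and $N=3$ \cite{JS}. Shan, Yan and Zhao conjectured that it is always the closure of an explicit generalized sheet, first at integer levels \cite{SYZ1} and then at rational levels \cite{SYZ2}. Recently, Adamovi\'c, Dai and Sun \cite{ADS} classified the quasi-lisse simple affine vertex algebras. Note that the variety of $L_k$ says nothing about $\W_k(\fsl(N),f)$ when $H_f(L_k)=0$.

For finite $W$-algebras of type $A$, the corresponding questions are settled. These algebras are truncated shifted Yangians \cite{BK}, their primitive ideals are controlled by those of $U(\gl(N))$ \cite{Lo}, and the varieties of the latter are given by the Robinson--Schensted shape \cite{Jo}.

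In this article, we give the affine answer for all $f$ and all non-critical $k$. Suppose that $\kappa=p/u$ with coprime positive integers $p,u$. Let $\mathcal P$ be the set of partitions of $N$ with all parts at most $p$. For $\nu=(\nu_1,\dots,\nu_r)\in\mathcal P$, let $X_\nu\subset\gl(N)$ be the closure of the set of conjugates of the block diagonal matrices
\[
\operatorname{diag}(c_1+y_1,\dots,c_r+y_r),\qquad c_i\in\C,\quad y_i\in\gl(\nu_i),\quad y_i^u=0.
\]
If $f$ has Jordan type $\lambda$, let $\nu(f)$ be the greatest $\nu\in\mathcal P$, in the dominance order, such that
\begin{equation}\label{ineq}
\lambda_1+\dots+\lambda_j\leq\sum_i\min(\nu_i,ju)\quad\text{for all }j\geq1.
\end{equation}
It exists because the right hand side is a partial sum of the transpose $\nu^t$, and a minimum of concave sequences is concave. Note that $\nu(0)=(p,\dots,p,N\bmod p)$.

\begin{Theorem}\label{Main}
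Let $N\geq2$ and let $f\in\fsl(N)$ be nilpotent. If $k+N=p/u$ as above, then
\[
X_{\W_k(\fsl(N),f)}=X_{\nu(f)}\cap\mathcal S_f.
\]
In particular, $X_{L_k(\fsl(N))}=X_{\nu(0)}\cap\fsl(N)$. If $k+N\notin\Q_{\geq0}$, the variety is all of $\mathcal S_f$.
\end{Theorem}

The case $f=0$ is the conjecture of \cite{SYZ1} and \cite{SYZ2} in type $A$. The general case solves the problem of Kac and Wakimoto for $\fsl(N)$. Rationality refers to the conformal vector of an even good grading, as in \cite{AvE}.

\begin{Theorem}\label{Rat}
For $N\geq2$ and $k\neq-N$, the following are equivalent.
\begin{enumerate}
\item $\W_k(\fsl(N),f)$ is lisse.
\item $\W_k(\fsl(N),f)$ is rational.
\item $k+N=p/u$ with $p\geq N$, and $f$ has Jordan type $(u,\dots,u,N\bmod u)$.
\end{enumerate}
Moreover, $\W_k(\fsl(N),f)$ is quasi-lisse if and only if $k+N=p/u$ with $p\geq N$ and $f^u=0$.
\end{Theorem}

In Section 2, we attach an ideal to each point of an associated variety, imitating Losev's construction \cite{Lo}. In Section 3, we define ideals $I_\nu$ by Wakimoto realizations and compute the growth of their quotients. In Section 4, we show that the annihilator of every irreducible highest weight module is some $I_\nu$. This also classifies the irreducible highest weight modules of $L_k(\fsl(N))$. In Section 5, we prove Theorems \ref{Main} and \ref{Rat}. In Section 6, we apply them to the $W$-algebra of \cite{U1}. The appendix proves an auxiliary simplicity statement, which is not needed for $f=0$.

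The use of left cells in Section 4 follows the finite theory of Joseph and Vogan. The role of affine cells for $L_k$ is put forward in \cite{SYZ1} and \cite{SYZ3}, and we understand that Dhillon and F\ae rgeman have announced related results. We do not use those results.

\section{Ideals attached to modules and points}

In this section, all vertex algebras are conformal with semisimple $L_0$. Thus an ideal of $B$ is the same as a subspace stable under the algebra $\mathcal U_B\subset\operatorname{End}B$ generated by all modes, and it is graded. For a linear form $\ell$ on $B$, the largest ideal contained in $\ker\ell$ is
\[
I(\ell)=\{b\in B\mid\ell(\mathcal U_Bb)=0\}.
\]
The ideals of $B_1\otimes B_2$ are the subspaces stable under $\mathcal U_{B_1}\otimes\mathcal U_{B_2}$. Hence
\begin{equation}\label{tensor}
I(\ell_1\otimes\ell_2)=I(\ell_1)\otimes B_2+B_1\otimes I(\ell_2).
\end{equation}
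For a module $M$, we write $\Ann M$ for the ideal $\{b\mid Y_M(b,z)=0\}$.

\begin{Lemma}\label{ann}
Let $M$ be an irreducible $B$-module with semisimple $L_0$ and let $v$ be an eigenvector. Let $v^*$ be a linear form with $v^*(v)=1$ which vanishes on the other eigenspaces. Then $\Ann M=I(\ell)$ for $\ell(b)=v^*(Y(b,1)v)$.
\end{Lemma}
\begin{proof}
Let $J$ be an ideal acting non-trivially on $M$. The vectors killed by $J$ form a proper submodule, so $v$ is not among them. By associativity \cite[Section 4.5]{LL}, the vectors $b_{(n)}v$ with $b\in J$ span a submodule. It is non-zero, so it contains $v$, and $\ell(J)\neq0$. Thus $I(\ell)\subset\Ann M$. The converse is clear.
\end{proof}

Let $R_B=B/B_{(-2)}B$. The associated variety $X_B$ is the set of algebra homomorphisms $R_B\to\C$. We regard a point $y\in X_B$ as a linear form on $B$. For an ideal $J$, we then have
\begin{equation}\label{point}
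y\in X_{B/J}\iff J\subset I(y).
\end{equation}

Li's filtration $F^nB$ is spanned by the vectors $a^1_{(-n_1-1)}\cdots a^s_{(-n_s-1)}\vac$ with $n_i\geq0$ and $\sum n_i\geq n$. The algebra $\gr B$ is commutative and is generated by $R_B$ as a differential algebra \cite{Li05}. Let $\mathfrak m\subset R_B$ be the maximal ideal of $y$, and let $\mathfrak n\subset\gr B$ be the ideal generated by all $\partial^i\mathfrak m$. We denote by $T_y^{n,s}$ the part of $\mathfrak n^s/\mathfrak n^{s+1}$ of Li degree $n$.

We call a homomorphism $\phi\colon A\to B$ \emph{unramified at} $y$ if $\mathfrak m/\mathfrak m^2$ is spanned by elements $b^\alpha\in\phi(A)\cap\ker y$. Since $\partial^i(\mathfrak m^2)\subset\mathfrak n^2$, in this case
\begin{equation}\label{span}
T_y^{n,s}\text{ is spanned by the symbols of }b^{\alpha_1}_{(-n_1-1)}\cdots b^{\alpha_s}_{(-n_s-1)}\vac\text{ with }\textstyle\sum n_i=n.
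\end{equation}

\begin{Lemma}\label{dense}
If $\phi$ is unramified at $y$, then $I(y\circ\phi)=\phi^{-1}(I(y))$.
\end{Lemma}
\begin{proof}
Put $I=I(y\circ\phi)$. Only $\phi(I)\subset I(y)$ needs a proof. Let $G^j$ be the span of the vectors
\[
c^1_{(-m_1)}\cdots c^s_{(-m_s)}b\qquad(s\geq0,\ c^i\in\ker y,\ b\in B,\ m_i\geq1,\ \textstyle\sum m_i\geq j).
\]
We have $a_{(n)}G^j\subset G^{j-n-1}$ for all $a\in B$ and $n\in\Z$. For $n<0$, this follows by subtracting $y(a)\vac$ from $a$. For $n\geq0$, it follows by induction on $s$ from
\[
[a_{(n)},c_{(-m)}]=\sum_{l\geq0}\binom nl(a_{(l)}c)_{(n-m-l)}.
\]
The ideal $\mathfrak n^j$ is spanned by symbols of elements of $G^j$. So \eqref{span} gives $F^nB\subset\phi(A)+G^j+F^{n+1}B$ for all $n$. Since $F^jB\subset G^j$, we obtain $B=\phi(A)+G^j$ for all $j$.

Let $a\in\phi(I)$ and $n\in\Z$. The form $b\mapsto y(a_{(n)}b)$ vanishes on $\phi(A)$. It also vanishes on $G^{n+2}$, because $y(G^1)=0$. Hence it is zero. By associativity and skew-symmetry, the vectors $a_{(n)}b$ span the ideal of $B$ generated by $\phi(I)$. This ideal therefore lies in $I(y)$.
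\end{proof}

\section{Induced ideals and their growth}

In Sections 3 and 4, we fix $\kappa=p/u>0$. Let $V_N$ be the affine vertex algebra of $\gl(N)$ with the form $(\kappa-N)\tr(xy)+\tr(x)\tr(y)$, and let $L_N$ be its simple quotient. The algebra $V_N$ is the tensor product of $V^k$ and a simple Heisenberg vertex algebra, so we identify the ideals of $V_N$ and $V^k$. We identify $X_{V_N}$ with $\gl(N)$ by the trace form. The ideal $I(\xi)$ depends only on the conjugacy class of $\xi$. By \eqref{tensor}, it does not change when a scalar is added to $\xi$. The maximal ideal is $I(0)$.

Let $N=N_1+\dots+N_r$, and let $\gl(N)=\fu^-\oplus\mathfrak l\oplus\fu$ be the block decomposition. Let $\mathcal M$ be the $\beta\gamma$-system with generators $\beta_\alpha,\gamma_\alpha$ for the roots $\alpha$ of $\fu$. They have conformal weights $1,0$ and $\mathfrak h$-weights $\alpha,-\alpha$. We recall the parabolic Wakimoto realization of Feigin and Frenkel.

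\begin{Theorem}[Section 6.3 in \cite{Fr}]\label{wak}
There is a homomorphism
\[
\omega\colon V_N\to\mathcal M\otimes V_{N_1}\otimes\dots\otimes V_{N_r}
\]
preserving conformal weights and $\mathfrak h$-weights. The induced map of associated varieties is the moment map
\[
\exp(\fu)\times\fu^-\times\mathfrak l\to\gl(N),\qquad(g,y,\eta)\mapsto g(\eta+y)g^{-1}.
\]
\end{Theorem}

The differential of this map at $(1,0,\eta)$ is $(x,y,\eta')\mapsto[x,\eta]+y+\eta'$. So $\omega$ is unramified at $(1,0,\eta)$ if distinct blocks of $\eta$ have no common eigenvalue.

\begin{Definition}
For ideals $J_i\subset V_{N_i}$, let $\Ind(J_1,\dots,J_r)$ be the kernel of $V_N\to\mathcal M\otimes\bigotimes_iV_{N_i}/J_i$. For a composition $\nu$ of $N$ with parts at most $p$, let $I_\nu$ be the kernel of
\[
V_N\to B_\nu=\mathcal M\otimes L_{\nu_1}\otimes\dots\otimes L_{\nu_r}.
\]
\end{Definition}

The \emph{growth} of a series $P(q)$ is $\lim_{T\to+0}6\pi^{-2}T\log P(e^{-T})$. The growth of a graded space is that of its character. For $n\leq p$, the level of $L_n$ is admissible, and the following is known.

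\begin{Theorem}[\cite{A15a}; \cite{KW88}, see also \cite{AvEM}]\label{adm}
For $n\leq p$, we have $X_{L_n}=\{c+y\mid c\in\C,\ y^u=0\}$, and $L_n$ has growth $n^2-(n^3-n)/pu$.
\end{Theorem}

\begin{Lemma}\label{lower}
If $\xi\in X_\nu$, then $I_\nu\subset I(\xi)$. A nilpotent element of type $\lambda$ lies in $X_\nu$ if and only if \eqref{ineq} holds.
\end{Lemma}
\begin{proof}
Put $Y=\prod_iX_{L_{\nu_i}}\subset\mathfrak l$. The variety of $V_N/I_\nu$ is closed, is stable under conjugation, and contains $Y$ by Theorem \ref{wak}. This proves the first claim.

The set $GL(N)\cdot(Y+\fu^-)$ is closed, and a generic element of $Y+\fu^-$ is conjugate into $Y$. So this set is $X_\nu$. Its nilpotent part is the closure of the orbit induced from the orbits of types $(u,\dots,u,\nu_i\bmod u)$. The type of the induced orbit is the sum of these partitions \cite[Chapter 7]{CM}. Its $j$-th partial sum is $\sum_i\min(\nu_i,ju)$.
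\end{proof}

\begin{Theorem}\label{growth}
The growth of $V_N/I_\nu$ is $N^2-\frac1{pu}\sum_i(\nu_i^3-\nu_i)$.
\end{Theorem}
\begin{proof}
By Theorem \ref{adm}, this number is the growth of
\[
P(q)=\sum_dP_dq^d=\prod_{n\geq1}(1-q^n)^{-2\dim\fu}\prod_i\ch L_{\nu_i}(q).
\]

For the upper bound, take $\zeta$ in the center of $\mathfrak l$ with $1\leq\alpha(\zeta)\leq C$ for all roots $\alpha$ of $\fu$. The $\zeta$-weights of $(V_N)_d$ are at least $-Cd$. A monomial in $B_\nu$ of conformal weight $d$ with $m$ undifferentiated factors $\gamma_\alpha$ has $\zeta$-weight at most $Cd-m$. So only monomials with $m\leq2Cd$ occur in the image of $(V_N)_d$, and
\[
\dim(V_N/I_\nu)_d\leq(2Cd+1)^{\dim\fu}P_d.
\]

For the lower bound, take $y=(1,0,\eta)\in X_{B_\nu}$, where the blocks of $\eta$ are distinct scalars. The map $V_N\to B_\nu$ is unramified at $y$, and for the $b^\alpha$ we can take the images of $x-\tr(\eta x)\vac$ with $x\in\gl(N)$. The vectors in \eqref{span} then come from $(V_N)_{\leq n+s}$. Vectors with independent symbols are independent, so
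\[
\dim(V_N/I_\nu)_{\leq d}\geq\sum_{n+s\leq d}\dim T_y^{n,s}.
\]
Now $\gr B_\nu$ is the tensor product of a differential polynomial ring in $2\dim\fu+r$ variables with $\gr L'$, where $L'$ is the product of the $\fsl(\nu_i)$-parts of the $L_{\nu_i}$. The algebra $\gr L'$ is graded both by Li degree and by conformal weight, hence also by their difference, the polynomial degree. Moreover, $y$ restricts to the origin of $X_{L'}$. Therefore $\sum_{n+s=d}\dim T_y^{n,s}=P_d$. Neither polynomial factors nor partial summation change the growth.
\end{proof}

The function $\sum_i\nu_i^3$ is strictly increasing for the dominance order. So Theorem \ref{growth} has the following consequence.

\begin{Corollary}\label{strict}
If $\mu,\nu\in\mathcal P$ satisfy $\nu\leq\mu$ and $I_\mu\subset I_\nu$, then $\mu=\nu$.
\end{Corollary}

\section{Annihilators of irreducible highest weight modules}

For $a\in\C^N$, let $M(a)$ and $L(a)$ be the Verma module and the irreducible $V_N$-module with highest weight $(a_1+1,\dots,a_N+N)$. We grade them by the Sugawara operator $L_0$. We extend $a$ to a sequence by $a_{i+N}=a_i-\kappa$. The positive real roots correspond to the pairs $i<j$ with $i\not\equiv j\bmod N$, up to translation by $N$. The $\rho$-shifted highest weight takes the value $a_i-a_j$ on such a root.

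We call $i,j\in\{1,\dots,N\}$ \emph{linked} if $a_i-a_j\in\frac1u\Z$. We write $i\prec j$ if $a_{j'}-a_i\in\Z_{\geq0}$ for some $j'>i$ with $j'\equiv j\bmod N$. Since $\kappa>0$, this is a strict partial order.

\begin{Definition}
A subset of $\{1,\dots,N\}$ is \emph{admissible} if it is an antichain of pairwise linked indices. We call $a$ admissible if the whole set is admissible. The \emph{shape} $\sh(a)$ is the partition whose $j$-th partial sum is the largest size of a union of $j$ admissible subsets.
\end{Definition}

For a single linkage class, Greene's theorem \cite{Gr} says that this is a partition, and that its transpose is defined in the same way by chains. In general, $\sh(a)$ is the union of the shapes of the linkage classes.

Suppose that all indices are linked. The terms of $(a_i-a_1)_{i\in\Z}$ which are integers form a sequence $(b_j)_{j\in\Z}$ with $b_{j+N}=b_j-p$, and $a$ is admissible exactly when $(b_j)$ is strictly decreasing. This forces $N\leq p$, so $\sh(a)\in\mathcal P$ for every $a$. It also shows that the admissible vectors form finitely many lines. Hence
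\begin{equation}\label{closed}
\{a\in\C^N\mid\sh(a)\geq\nu\}\text{ is Zariski closed for every }\nu.
\end{equation}
An admissible $a$ is an admissible weight whose integral root system is isomorphic to that of the vacuum. In this case, $L(a)$ is an $L_N$-module by the main theorem of \cite{A16}.

\begin{Theorem}\label{prim}
For every $a\in\C^N$, we have $\Ann L(a)=I_{\sh(a)}$.
\end{Theorem}

We prepare three lemmas. The affine Weyl group $\widehat W$ acts on $\C^N$ by permuting the extended sequences. Let $M$ be a graded module in the category $\mathcal O$ whose irreducible subquotients are $L(b)$ with $b$ in one $\widehat W$-orbit. If $\ch M=\sum_bc_b\ch M(b)$, we write $[M]$ for the formal sum $\sum_bc_b\,b$. Every formal sum supported on the orbit has a unique expansion in the $[L(b)]$.

\begin{Lemma}\label{twist}
Let $w\in\widehat W$. If $[L(b)]$ occurs in the expansion of $w[L(a)]$, then $\Ann L(a)\subset\Ann L(b)$.
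\end{Lemma}
\begin{proof}
Fix an ideal $I$. It suffices to show that the span of the $[M]$ with $I\subset\Ann M$ is stable under each simple reflection $s$. Let $E,F$ be the corresponding Chevalley generators. Let $M'\subset M$ be the largest submodule on which $F$ is locally nilpotent. Then $s[M']=-[M']$, so we may replace $M$ by $M/M'$ and assume that $F$ is injective.

Let $TM$ be $M[F^{-1}]/M$ twisted by $e^{\ad E}e^{-\ad F}e^{\ad E}$. This is Arkhipov's twisting functor (see \cite{A04}). Comparing characters on each root string gives $[TM]=s[M]$.

The span of the modes of elements of $I$ is stable under $\ad E$ and $\ad F$. They act on it locally nilpotently, since each mode has bounded degree in the currents. For such a mode $X$ and for $v\in M$, we get
\[
F^nXF^{-j}v=\sum_l\binom nl(\ad F)^l(X)F^{n-l-j}v=0\qquad(n\gg0).
\]
So $I$ kills $M[F^{-1}]$, and it also kills $TM$.
\end{proof}

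We use the character formula of Kashiwara and Tanisaki \cite[Theorem 1.1]{KT} in the following form. Let $W(a)\subset\widehat W$ be the integral Weyl group, and let $a^+$ be the dominant element of $W(a)a$. Let $C_z=\sum_yP_{y,z}(1)y$ be the Kazhdan--Lusztig basis of $\Z W(a)$, and let $D_w$ be the dual basis of formal sums. Then
\begin{equation}\label{KT}
D_wa^+=\begin{cases}[L(wa^+)]&\text{if $w$ is longest in $w\operatorname{Stab}(a^+)$},\\0&\text{otherwise.}\end{cases}
\end{equation}
The second line holds because $D_ws=-D_w$ whenever $ws>w$.

\begin{Lemma}\label{blocks}
\begin{enumerate}
\item Exchanging two adjacent unlinked entries of $a$ does not change $\Ann L(a)$.
\item If $a=(a^1,\dots,a^r)$ and distinct blocks are unlinked, then
\[
\Ann L(a)=\Ind(\Ann L(a^1),\dots,\Ann L(a^r)).
\]
\item $I_\nu$ does not depend on the order of the parts, and $\Ind(I_{\nu^1},\dots,I_{\nu^r})=I_{\nu^1\cup\dots\cup\nu^r}$.
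\end{enumerate}
\end{Lemma}
\begin{proof}
(1) The exchange $s$ matches the positive integral roots of $a$ and $sa$. So $s[L(a)]=[L(sa)]$ by \eqref{KT}, and Lemma \ref{twist} applies in both directions.

(2) By Lemma \ref{ann} and \eqref{tensor}, adding a constant to all entries of $a^i$ does not change $\Ann L(a^i)$. After such shifts, the $V_N$-module $\mathcal M\otimes\bigotimes_iM(a^i)$ has the character of $M(a)$. Since $W(a)=\prod_iW(a^i)$, formula \eqref{KT} shows that $\mathcal M\otimes\bigotimes_iL(a^i)$ has the character of $L(a)$. Hence it is isomorphic to $L(a)$. As $\mathcal M$ is simple, the claim follows from Lemma \ref{ann} and \eqref{tensor}.

(3) By (2), $I_\nu=\Ann L(a)$ for any concatenation $a$ of mutually unlinked admissible vectors of lengths $\nu_i$. Now apply (1) and (2) to such vectors.
\end{proof}

\begin{Lemma}\label{cell}
Suppose that all indices are linked and $a$ is not admissible. Then there is an infinite subset of $W(a)a$ containing $a$ on which the annihilator and the shape are constant.
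\end{Lemma}
\begin{proof}
Write $a=wa^+$ with $w$ longest in its coset. Then $w\neq1$. Let $\Gamma$ be the left cell of $w$. Its elements have the same right descent set \cite{KL}, so they are all longest in their cosets. In particular, the vectors $za^+$ with $z\in\Gamma$ are distinct.

For a simple reflection $s$ of $W(a)$, the coefficient of $D_z$ in $(1+s)D_y$ is the coefficient of $C_y$ in $(1+s)C_z$. The non-vanishing of these coefficients generates the left preorder. By \eqref{KT} and Lemma \ref{twist}, $\Ann L(za^+)$ is therefore constant on $\Gamma$.

The group $W(a)$ is the affine symmetric group permuting the sequence $(b_j)$. Since $w$ is longest in its coset, its inversions correspond to the pairs $i<j$ with $b_i\leq b_j$. So the subsets whose order is reversed by $w$ correspond to the chains of $\prec$. This means that $\sh(a)^t$ is the partition attached to $w$ by Lusztig and Shi, and likewise for each $z\in\Gamma$. The fibers of their map are the two-sided cells (\cite{Lu}, \cite{Sh}), so the shape is constant on $\Gamma a^+$.

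Finally, every left cell of the affine symmetric group other than $\{1\}$ is infinite. This follows from the description of the cells in \cite{Xi}, because a non-regular unipotent element of $SL(N)$ has an infinite reductive centralizer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prim}]
We use induction on $N$. If $a$ is admissible, both sides are the maximal ideal. If there are at least two linkage classes, the claim follows from Lemma \ref{blocks} and the induction hypothesis.

In the remaining case, let $\mathcal E$ be the set given by Lemma \ref{cell}, and put $I=\Ann L(a)$. Let $Y$ be an irreducible component of positive dimension of the Zariski closure of $\mathcal E$. Then $\mathcal E\cap Y$ is dense in $Y$. By Lemma \ref{ann}, $\Ann L(b)=I(\ell_b)$, where the highest weight matrix coefficient $\ell_b$ depends polynomially on $b$. Hence $I\subset\Ann L(b)$ for all $b\in Y$. In each conformal weight, this inclusion is an equality outside a proper closed subset of $Y$, by semicontinuity of rank. Similarly, \eqref{closed} gives $\sh(b)=\sh(a)$ on a dense open subset of $Y$.

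The sum of the coordinates is constant on $Y$, so some difference of coordinates is not. As $\C$ is uncountable, we can choose $b\in Y$ with at least two linkage classes such that $\Ann L(b)=I$ and $\sh(b)=\sh(a)$. The theorem is already proved for this $b$.
\end{proof}

\begin{Corollary}\label{modules}
$L(a)$ is a module over $L_k(\fsl(N))$ if and only if $\sh(a)=(p,\dots,p,N\bmod p)$.
\end{Corollary}
\begin{proof}
The maximal ideal annihilates the irreducible vacuum module, so it equals some $I_\nu$. Any such $\nu$ satisfies $\nu\leq\nu(0)$ and $I_{\nu(0)}\subset I_\nu$. So $\nu=\nu(0)$ by Corollary \ref{strict}.
\end{proof}

\begin{Remark}
For $L_{-5/2}(\fsl(4))$, the corollary asks for an admissible subset of size $3$. There are four subsets and four admissible lines in $\C^3$. This recovers the sixteen lines of highest weights found in \cite{APV}.
\end{Remark}

\section{Associated varieties of simple $W$-algebras}

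Let $(e,2x,f)$ be an $\fsl(2)$-triple, and let $H_f$ be the reduction for the grading by $\ad x$. We write $U=U(\fsl(N))$ and $\Zhu(V^k/I)=U/\bar I$. For an ideal $P$ of $U$, we write $\Var P$ for its associated variety.

\begin{Theorem}[\cite{A15a}, \cite{A15b}]\label{DS}
At every level, the reduction is concentrated in degree zero, and hence exact, on the Kazhdan--Lusztig category. For an ideal $I$ of $V^k$, we have
\[
X_{H_f(V^k/I)}=X_{V^k/I}\cap\mathcal S_f,\qquad\Zhu(H_f(V^k/I))=H_f(U/\bar I).
\]
Moreover, $H_f(V^k/I)\neq0$ if and only if $f\in X_{V^k/I}$.
\end{Theorem}

Here $\Zhu$ is the Ramond twisted Zhu algebra, and $H_f(U/\bar I)$ is the finite Hamiltonian reduction. Choose $\zeta$ in the centralizer of the triple such that $x+\zeta$ defines an even good grading, for example that of the left-justified pyramid. For the corresponding conformal vector, all generators of the $W$-algebra have positive integer weights. Li's operator $\Delta(\zeta,1)$ \cite{Li97} identifies the ordinary Zhu algebra for this conformal vector with $\Zhu$.

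The following statement is a form of the simplicity conjecture of \cite{KRW} and \cite{KW08}. Its proof is given in the appendix.

\begin{Theorem}\label{simple}
For $k\neq-N$, we have $\W_k(\fsl(N),f)=H_f(V^k/I(f))$.
\end{Theorem}

We now compute $I(\xi)$ for $\kappa=p/u$. Let $P(a)\subset U$ be the annihilator of the top component of $L(a)$. By Joseph's theorem (\cite{Jo}; see \cite{BMW} for arbitrary weights), $\Var P(a)$ is the closure of the nilpotent orbit of type $\lambda(a)$, where
\begin{equation}\label{RS}
\lambda(a)_1+\dots+\lambda(a)_j=\sum_{c\in\C/\Z}d_j(c).
\end{equation}
Here $d_j(c)$ is the largest size of a union of $j$ weakly increasing subsequences of $(a_1,\dots,a_N)$ with entries in $c$.

\begin{Lemma}\label{nilp}
Let $f$ be nilpotent of type $\lambda$. There is $a\in\C^N$ such that $\lambda(a)=\lambda$, $f\in X_{\sh(a)}$ and $I(f)=\Ann L(a)$.
\end{Lemma}
\begin{proof}
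Put $I=I(f)$. By \eqref{point} and Theorem \ref{DS}, $H_f(V^k/I)\neq0$. For the even conformal vector, its vacuum spans a one-dimensional module over $H_f(U/\bar I)$. Skryabin's equivalence turns this into an irreducible $U/\bar I$-module. The variety of its annihilator is the closure of the orbit of $f$ (\cite{Pr}, \cite{Lo}, \cite{Gi}). By Duflo's theorem, this annihilator is some $P(a)$. Thus $\lambda(a)=\lambda$, and Zhu's correspondence gives $I\subset\Ann L(a)=I_\nu$ with $\nu=\sh(a)$.

Each linkage class meets at most $u$ classes modulo $\Z$, and the subsequences in \eqref{RS} are chains for $\prec$. By Greene's theorem, a linkage class of shape $\mu$ contributes at most $\mu^t_1+\dots+\mu^t_{ju}$ to \eqref{RS}. Summing over the classes gives \eqref{ineq}. By Lemma \ref{lower}, $f\in X_\nu$ and $I_\nu\subset I$.
\end{proof}

\begin{Lemma}\label{allpoints}
For every $\xi\in\gl(N)$, there is $\nu\in\mathcal P$ with $I(\xi)=I_\nu$ and $\xi\in X_\nu$.
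\end{Lemma}
\begin{proof}
We may assume that $\xi=\operatorname{diag}(c_1+f_1,\dots,c_r+f_r)$ with distinct $c_i$ and nilpotent $f_i$. The homomorphism $\omega$ is unramified at $(1,0,\xi)$. So Lemma \ref{dense} and \eqref{tensor} give
\[
I(\xi)=\Ind(I(f_1),\dots,I(f_r)).
\]
By Lemma \ref{nilp} and Theorem \ref{prim}, $I(f_i)=I_{\nu^i}$ with $f_i\in X_{\nu^i}$. Let $\nu$ be the union of the $\nu^i$. Then $I(\xi)=I_\nu$ by Lemma \ref{blocks}, and $\xi\in\prod_iX_{\nu^i}\subset X_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Theorems \ref{DS} and \ref{simple}, the variety in question is $X_{V^k/I(f)}\cap\mathcal S_f$. If $\kappa\notin\Q_{\geq0}$, then $V^k$ is simple \cite{GK}, so $I(f)=0$ and we are done.

Let $\kappa=p/u$. Take $\xi\in X_{V^k/I(f)}\cap\mathcal S_f$, and choose $\nu$ as in Lemma \ref{allpoints}. The set $X_\nu$ is a closed cone stable under conjugation, and the Kazhdan action contracts $\mathcal S_f$ to $f$. Hence $f\in X_\nu$, and $\nu\leq\nu(f)$ by Lemma \ref{lower}. On the other hand, Lemma \ref{lower} and \eqref{point} give
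\[
I_{\nu(f)}\subset I(f)\subset I(\xi)=I_\nu.
\]
By Corollary \ref{strict}, $\nu=\nu(f)$. So $\xi\in X_{\nu(f)}$. Taking $\xi=f$, we also obtain
\begin{equation}\label{If}
I(f)=I_{\nu(f)}.
\end{equation}
By Lemma \ref{lower}, this gives the opposite inclusion $X_{\nu(f)}\cap\mathcal S_f\subset X_{V^k/I(f)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Rat}]
If $\kappa\notin\Q_{\geq0}$, the variety is $\mathcal S_f$ and the Zhu algebra is the whole finite $W$-algebra, so all the conditions fail. Let $\kappa=p/u$, and let $\nu=\nu(f)$ have $r$ parts. By \eqref{ineq}, $r=1$ if and only if $p\geq N$ and $f^u=0$.

The conjugates of $X_\nu\cap\mathcal S_f$ form a dense open subset of the irreducible variety $X_\nu\cap\fsl(N)$. If $r\geq2$, some invariant polynomial is therefore non-constant on $X_\nu\cap\mathcal S_f$ and takes infinitely many values there, so there are infinitely many leaves. If $r=1$, the variety is the slice at $f$ to $\{y\mid y^u=0\}$. It has finitely many leaves, and it is a point exactly when $f$ lies in the open orbit. This proves the last statement and (1)$\Leftrightarrow$(3). The implication (3)$\Rightarrow$(2) is proved in \cite{AvE}.

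Assume (2). Then the Zhu algebra is finite dimensional \cite{DLM}. By Lemma \ref{nilp}, there are $L_{\nu_i}$-modules $L(a^i)$ with $\lambda(a^i)=(u,\dots,u,\nu_i\bmod u)$. Shift the $a^i$ by generic constants, and let $a$ be their concatenation. Then $\Ann L(a)=I(f)$ by Lemma \ref{blocks} and \eqref{If}, so $H_f(U/P(a))$ is a quotient of the Zhu algebra. Its associated variety is $\Var P(a)\cap\mathcal S_f$ (\cite{Lo}, \cite{Gi}), which is non-empty by \eqref{RS} and \eqref{ineq}. If $r\geq2$, we obtain non-zero quotients with infinitely many central characters, which is impossible. So $r=1$. The slice must also be a point, so $f$ has type $\lambda(a^1)$. This is (3).
\end{proof}

\section{A relationship with the $W$-algebra studied by Ueda}

Let $N=m+n$ with $m>n\geq1$, and let $f$ have type $(2^n,1^{m-n})$. In \cite{U1}, the $W$-algebra is realized by currents of $\gl(m)$ and $\gl(n)$ at the levels $k+n$ and $k+m$. For $\kappa=p/u$, condition \eqref{ineq} is automatic if $u\geq2$, and it reads $\nu\leq(m,n)$ if $u=1$. We obtain the following.

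\begin{Corollary}
If $k+n\in\Z_{\geq0}$, then $\nu(f)=(m,n)$, and the associated variety of $\W_k(\fsl(m+n),f)$ is a curve. For all other $\kappa=p/u$, we have $\nu(f)=\nu(0)$. At a non-critical level, the algebra is rational if and only if $m=n+1$ and $\kappa=p/2$ with $p\geq2n+1$ odd.
\end{Corollary}

Indeed, for $u=1$ the variety $X_{(m,n)}\cap\fsl(N)$ has dimension $2mn+1$, while the orbit of $f$ has dimension $2mn$.

\appendix
\section{The proof of Theorem \ref{simple}}

We bound from below the order of vanishing of a determinant of the $W$-algebra at each level. We then show that these bounds add up to its degree, so that all of them are attained. Large level limits of $W$-algebras are studied in \cite{CL}, and reductions of Jantzen sum formulas are used in \cite{GK} and \cite{ADS}.

Here $\g=\fsl(N)=\bigoplus_j\g_j$ is graded by $\ad x$, and $\kappa$ is an indeterminate. We put $R=\C[\kappa]$ and $K=\C(\kappa)$, and write $V_R$, $\W_R$ and so on for the vertex algebras over these rings. Decompose $\g$ into irreducible $\fsl(2)$-modules of dimensions $2j_i+1$. Choose bases $v_{i,s}\in\g_{s-j_i}$ of them with $[f,v_{i,s}]=v_{i,s-1}$. We set
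\[
Z=\prod_i\prod_{n\geq1}\frac1{1-q^{j_i+n}},\qquad\Theta=\sum_i(2j_i+1)\sum_{n\geq1}\frac{q^{j_i+n}}{1-q^{j_i+n}}.
\]

\subsection{The degree of a determinant}

Given free generators $W^i$ of $\W_R$ of weights $j_i+1$, the weight $d$ part has a basis of ordered monomials $w_{\mathbf i}=W^{i_1}_{(-n_1)}\cdots W^{i_s}_{(-n_s)}\vac$. We define
\[
\psi_{\mathbf i}=W^{i_s}_{(2j_{i_s}+n_s)}\cdots W^{i_1}_{(2j_{i_1}+n_1)}\colon(\W_R)_d\to(\W_R)_0=R,\qquad\mathcal D_d=\det\big(\psi_{\mathbf i}(w_{\mathbf i'})\big).
\]

\begin{Lemma}\label{degree}
The generators can be chosen so that each $\mathcal D_d$ is non-zero of degree $[q^d]Z\Theta$.
\end{Lemma}
\begin{proof}
By \cite[Sections 2 and 4]{KW04}, whose argument works over $R$, the BRST complex is quasi-isomorphic to a subcomplex with the following free generators:
\begin{itemize}
\item $J^v$ of weight $1+j$, for $v\in\g_{-j}$ and $j\geq0$;
\item $\Phi^v$ of weight $\frac12$, for $v\in\g_{1/2}$;
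\item ghosts $\varphi^v$ of weight $j$ and cohomological degree $1$, for $v\in\g_{-j}$ and $j>0$.
\end{itemize}
We put $\varphi^v=0$ for $v\in\g_{\geq0}$. For $v\in\g_{1/2}$, we put $J^v=\pm\Phi^v$, with the sign which makes \eqref{diff} hold.

Multiply each generator of weight $\Delta$ by $\epsilon^{2\Delta-1}$, and put $\eta=\epsilon^2\kappa$. In the formulas of \cite{KW04}, the non-scalar terms of the OPEs and the quadratic terms of the differential $d_0$ then acquire a factor $\epsilon$. The level enters only through $\epsilon^2k$. So the rescaled generators span a complex over $S=\C[\epsilon,\eta]$, graded by the degree in $\epsilon$. Modulo $\epsilon$, we have
\begin{equation}\label{diff}
d_0J^v=\varphi^{[f,v]}+\eta\,\partial\varphi^v,\qquad d_0\varphi^v=0.
\end{equation}
The only OPEs which survive modulo $\epsilon$ are $\eta(v|v')/(z-w)^2$ on $\g_0$ and $(f|[v,v'])/(z-w)$ on $\g_{1/2}$.

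Modulo $(\epsilon,\eta)$, the cohomology is the polynomial ring in the $\partial^nJ^{v_{i,0}}$, placed in degree zero. In each conformal weight, we have a finite complex of graded free $S$-modules of finite rank. By the graded Nakayama lemma, its cohomology lies in degree zero, is free, and commutes with base change. So the cocycles
\[
w^i=\sum_{0\leq s\leq j_i+1/2}(-\eta\partial)^sJ^{v_{i,s}}
\]
of \eqref{diff} lift to homogeneous cocycles $\epsilon^{2j_i+1}W^i$, and the $W^i$ freely generate $\W_R$.

Only the last term of $w^i$ contributes to its OPEs. Hence
\[
w^i(z)w^{i'}(w)\sim\frac{c_{ii'}\,\eta^{2j_i+1}}{(z-w)^{2j_i+2}}.
\]
The two forms above are non-degenerate, and distinct isotypic components are orthogonal for them. So $(c_{ii'})$ is non-degenerate, and $c_{ii'}=0$ unless $j_i=j_{i'}$. Thus the modes $w^i_{(-n)}$ and $w^i_{(2j_i+n)}$ with $n\geq1$ form a non-degenerate Heisenberg algebra over $\C(\eta)$.

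Let $M$ be the sum of $2j_i+1$ over all factors of all monomials of weight $d$, so that $M=[q^d]Z\Theta$. We have shown that $\epsilon^{2M}\mathcal D_d$ lies in $\C[\epsilon,\epsilon^2\kappa]$ and is non-zero modulo $\epsilon$. This says that $\deg\mathcal D_d=M$.
\end{proof}

\subsection{The order of vanishing at one level}

Fix $c\in\C$. Let $A$ be the local ring of $R$ at $\tau=\kappa-c$, and let $V'_A\subset V_K$ be the lattice dual to $V_A$ for the Shapovalov form. Let $\delta(z)$ be the Weyl denominator, and put $\chi_\mu(z)=\delta(z)^{-1}\sum_w\operatorname{sgn}(w)z^{w(\mu+\rho)}$. The vacuum determinant formula of Gorelik and Kac \cite{GK} states that $\ch(V'_A/V_A)=\ch V^k\cdot F_c(q,z)$, where
\[
F_c(q,z)=\sum_{\substack{\alpha\text{ a root},\ n,r\geq1\\nc+(\rho,\alpha)=r}}q^{nr}\chi_{-r\alpha}(z)+\delta_{c,0}(N-1)\sum_{n,r\geq1}q^{nr}.
\]
We write $F_c(q)=F_c(q,q^x)$.

Every subquotient of $V_K/\tau^nV_A$ is a union of finite extensions of objects of the Kazhdan--Lusztig category. So $H_f$ is exact on these modules, and it sends $V_K/\tau^nV_A$ to $\W_K/\tau^n\W_A$. Let $\mathcal L\subset\W_K$ be the $\W_A$-submodule with $\mathcal L/\W_A=H_f(V'_A/V_A)$.

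\begin{Lemma}\label{char}
We have $\ch(\mathcal L/\W_A)=Z\,F_c(q)$.
\end{Lemma}
\begin{proof}
Let $\mathbb V(\mu,n)$ be the Weyl module at $\kappa=c$ with highest weight $\mu$ and top degree $n$. We consider only pairs with $(\mu,\mu+2\rho)=2cn$. Let $\mathcal C$ be the category of $\Z_{\geq0}$-graded $V_A$-modules with finite dimensional components, whose irreducible subquotients are quotients of such $\mathbb V(\mu,n)$. By the Sugawara construction, $\mathcal C$ contains these Weyl modules and $V'_A/V_A$.

The reduction of $\mathbb V(\mu,n)$ has character $Zq^n\chi_\mu(q^x)$ (\cite{KRW}, \cite{A15a}). It starts in degree at least $n-C\sqrt n$ for a constant $C$. An object of $\mathcal C$ concentrated in degrees $\geq n_0$ is a union of finite extensions of quotients of $\mathbb V(\mu,n)$ with $n\geq n_0$. So for fixed $d$ and large $n_0$, the additive function $M\mapsto\dim H_f(M)_d$ vanishes on such objects. Modulo them, every class in the Grothendieck group of $\mathcal C$ is a finite combination of Weyl modules, with coefficients determined by its character. Applying this to $V'_A/V_A$ proves the lemma.
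\end{proof}

In particular, $F_c(q)$ has no negative powers of $q$, and $\mathcal L_0=\tau^{-m}A$ with $m=F_c(0)$. Put $\W_d^\sharp=\{w\in(\W_K)_d\mid\psi_{\mathbf i}(w)\in A\text{ for all }\mathbf i\}$. Since $\mathcal L$ is a $\W_A$-module, we have
\begin{equation}\label{sandwich}
\tau^{-m}(\W_A)_d\subset\mathcal L_d\subset\tau^{-m}\W_d^\sharp.
\end{equation}
Comparing lengths, we obtain
\begin{equation}\label{order}
0\leq[q^d]\,Z\cdot\big(F_c(q)-F_c(0)\big)\leq\operatorname{ord}_{\kappa=c}\mathcal D_d.
\end{equation}

\subsection{The sum over all levels}

\begin{Lemma}\label{sum}
We have $\sum_c\big(F_c(q)-F_c(0)\big)=\Theta$.
\end{Lemma}
\begin{proof}
By \eqref{order}, the sum is finite in each degree. Only rational $c$ contribute. For a large integer $T$, put $S_T=\sum_{c\leq T}F_c$. The condition $c\leq T$ means $r\leq nT+(\rho,\alpha)$. The term $q^{nr}\chi_{-r\alpha}(q^x)$ has order at least $(n-C)r$ for a constant $C$, so we may rearrange the sum freely. Put $\beta=w\alpha$ and $\theta=q^nz^{-\beta}$, and sum the geometric series in $r$. This gives
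\begin{equation}\label{ST}
S_T(q,z)=\sum_{n\geq1}\Bigg(\frac{(N-1)q^n}{1-q^n}+\sum_\beta\frac\theta{1-\theta}\bigg(1-\theta^{nT}\,\frac{\delta(z\theta^{\beta^\vee})}{\delta(z)}\bigg)\Bigg).
\end{equation}
Substitute $z=q^xe^{t\zeta}$ with $\zeta\in\mathfrak h$ regular, and take the constant term in $t$ of each summand. We obtain
\[
S_T(q)=\Theta_0+\sum_{l\in\frac12\Z}q^{lT}P_l(q,T),\qquad\Theta_0=\sum_{n\geq1}\sum_{j\neq n}\dim\g_j\,\frac{q^{n-j}}{1-q^{n-j}}.
\]
Here $P_l$ collects the remaining terms with $n(n-\beta(x))=l$. It is a polynomial in $T$ whose coefficients are rational in $q^{1/2}$.

For $l>0$, the order of $P_l$ in $q$ is at least $-Cl$ for a constant $C$, so these terms tend to zero as $T\to\infty$. Only finitely many $l<0$ occur, and all these $P_l$ vanish. Otherwise the least $l$ with $P_l\neq0$ would produce a negative power of $q$ in $S_T$ for large $T$. It remains to show that $\Theta_0+P_0\equiv\Theta$, where $\equiv$ means equality up to a term independent of $q$.

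The terms of $P_0$ have $\beta(x)=n$. For them, $\theta=e^{-t\beta(\zeta)}$ and $z\theta^{\beta^\vee}=q^xe^{ts_\beta\zeta}$. Let $\Pi$ be the product of the positive roots of $\g_0$. Up to a factor independent of $\zeta$, we have
\[
\delta(q^xe^{t\zeta})=\Pi(\zeta)\big(1+t\Lambda(\zeta)+O(t^2)\big),\qquad\Lambda=-\sum_{\gamma(x)>0}\bigg(\frac12+\frac{q^{\gamma(x)}}{1-q^{\gamma(x)}}\bigg)\gamma.
\]
Therefore
\[
P_0\equiv\sum_{\beta(x)\in\Z_{>0}}\frac{\Pi(s_\beta\zeta)}{\Pi(\zeta)}\,\Lambda(\beta^\vee).
\]
Consider the roots joining two eigenspaces of $x$ on $\C^N$, of dimensions $d\geq d'$. The value $\Lambda(\beta^\vee)$ is the same for all of them. The product of the two Vandermonde factors of $\Pi$ lies in the Specht module with columns of lengths $d,d'$. On this module, the sum of all transpositions acts by the sum of contents $d'-\binom d2-\binom{d'}2$. Transpositions inside one eigenspace act on the product by $-1$. So the ratios $\Pi(s_\beta\zeta)/\Pi(\zeta)$ for our roots add up to $d'$. As the two eigenvalues differ by an integer, $d'$ is the number of Jordan blocks of $f$ meeting both eigenspaces. Inside one Jordan block, the positive coroots add up to the restriction of $2x$. Hence
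\[
P_0\equiv\Lambda(2x)\equiv-\sum_{h>0}2h\dim\g_h\,\frac{q^h}{1-q^h}.
\]
Since $q^{-h}/(1-q^{-h})\equiv-q^h/(1-q^h)$, the coefficient of $q^h/(1-q^h)$ in $\Theta_0+P_0$ is
\[
\sum_{\substack{-h<j\leq h\\j\in h+\Z}}\dim\g_j-2h\dim\g_h.
\]
The $i$-th irreducible summand of $\g$ contributes $2j_i+1$ if $h-j_i\in\Z_{>0}$, and $0$ otherwise. This is the coefficient in $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
By Lemmas \ref{degree} and \ref{sum}, the last two members of \eqref{order} have the same sum over $c$. So they are equal for every $c$, and \eqref{sandwich} gives $\mathcal L=\tau^{-m}\W^\sharp$.

Take $c=k+N\neq0$, and let $J\subset V^k$ be the image of $V_A\cap\tau^{m+1}V'_A$. By exactness,
\[
H_f(V^k/J)=\W_A/(\tau\W_A+\W_A\cap\tau^{m+1}\mathcal L)=\W_A/(\W_A\cap\tau\W^\sharp).
\]
The vacuum is non-zero in this quotient. Every non-zero homogeneous vector is sent to a non-zero multiple of it by some $\psi_{\mathbf i}$. So the quotient is simple. By Theorem \ref{DS} and \eqref{point}, $J\subset I(f)$, and $H_f(V^k/I(f))$ is a non-zero quotient of $H_f(V^k/J)$. Hence the two coincide.
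\end{proof}

\end{document}
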